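\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Y}{\langle Y\rangle}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\lm}{\mathrm{lm}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{The Quillen--Suslin theorem for free algebras over regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve Serre's problem for the algebra
$L[x_1,\dots,x_n]\langle y_1,\dots,y_g\rangle$, with central variables $x_i$
and free variables $y_j$, over any field $L$ of characteristic zero: all its
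finitely generated projective modules are free. This was known for $n\le1$
(Cohn, Bass) and for $g\le1$ (Quillen, Suslin).

More generally, finitely generated projective modules over a free algebra
$R\Y$ are extended from $R$ whenever $R$ is a commutative regular Noetherian
ring containing $\QQ$. In positive characteristic, we prove this for regular
affine algebras of dimension at most three.

The proof constructs bases over valuation rings by a Gr\"obner basis argument,
and then shows that freeness descends along blow-ups with regular centres.
\end{abstract}

\section{Introduction}

Serre's problem has shaped much of the theory of projective modules. It asks
whether finitely generated projective modules over a polynomial ring
$L[x_1,\dots,x_n]$ over a field are free, and it was solved by
Seshadri~\cite{Seshadri} for $n=2$ and by Quillen~\cite{Quillen} and
Suslin~\cite{Suslin76} in general. The answer was later carried over to Laurent
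polynomials~\cite{Swan} and to polynomial rings over a regular ring $R$
containing a field~\cite{Lindel,Popescu}, where the conclusion is that
projective modules are extended from $R$. We refer to~\cite{Lam} for the
history.

A second line of work deals with variables that do not commute. Projective
modules over the free algebra $L\Y$ are free by Cohn's weak
algorithm~\cite{Cohn}. In 1964, Bass~\cite{Bass64} proved that finitely
generated projective $R\Y$-modules are free when $R$ is a principal ideal
domain, and Dicks~\cite{Dicks} treated B\'ezout domains. For a regular
Noetherian ring $R$ of any dimension, Gersten~\cite{Gersten} showed that
$K_0(R\Y)=K_0(R)$, which determines projective modules up to stable
isomorphism.

In this paper, we join the two lines. We prove that \emph{every finitely
generated projective $R\Y$-module is extended from $R$ if $R$ is a regular
Noetherian ring containing $\QQ$}, or a regular affine algebra of dimension at
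most three over any field (Theorem~\ref{thm:main}). In particular, in
characteristic zero, finitely generated projective modules over
$L[x_1,\dots,x_n]\Y$ are free for all $n$ and $Y$. To our knowledge, this was
open already for $L[x_1,x_2]\langle y_1,y_2\rangle$.

The commutative proofs do not apply here. They single out one variable and
localize the ring generated by all the others at its maximal ideals, whereas in
$R\Y$ only the coefficients can be localized in this way. Nor is it enough that
all right ideals of $L\Y$ are free. A division ring $D$ has the same property,
yet $D[x_1,x_2]$ has a projective ideal that is not free as soon as $D$ is not
commutative~\cite{OS}.

Our approach is birational. A variant of Seshadri's reduction, controlled by
Gr\"obner bases, shows that a projective module becomes free over valuation
rings, and hence locally free after finitely many blow-ups of $\Spec R$. The
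main step is to undo one blow-up, which amounts to factoring a transition
matrix between two charts. That matrix need not be a product of elementary
matrices. We show that it belongs to a family of invertible matrices
parametrized by an affine space, and we move it inside this family, without
changing the module, until it is such a product. The ingredients include
Quillen's rescaling of variables~\cite{Quillen}, Lindel's use of \'etale
neighbourhoods~\cite{Lindel}, Nagata's substitution from Noether normalization,
and Suslin's method for factoring elementary groups over Laurent
polynomials~\cite{Suslin77}.

The descent works in every characteristic. The bound on the dimension in
positive characteristic comes only from the known results on principalization
of ideals.

\section{Free algebras over rings}

Coefficient rings are commutative with $1$. Modules are right modules, and
projective modules are finitely generated. We write $R\Y$ for the free
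$R$-algebra on a set $Y$. A projective module is the image of an idempotent
matrix, which involves finitely many letters, so we may and do assume that $Y$
is finite.

Let $P$ be a projective $R\Y$-module. Setting $Y=0$ gives a projective
$R$-module $P_0$, and $P$ is \emph{extended} if $P\cong P_0\otimes_RR\Y$. For
an $R$-algebra $S$ we put $P_S=P\otimes_RS$, and we say that $P$ is \emph{free
over $S$} if $P_S$ is a free $S\Y$-module.

We fix a rank $r$ and use the following groups:
\[
 \Gamma(S)=\mathrm{GL}_r(S\Y),\qquad
 G(S)=\{\gamma\in\Gamma(S):\gamma|_{Y=0}=1\}.
\]
The subgroup $E(S)\subseteq\Gamma(S)$ is generated by the elementary matrices
$e_{ij}(f)$ with $i\ne j$ and $f\in S\Y$. For $h\in S$, we let $\Gamma(S,h)$ be
the kernel of $\Gamma(S)\to\Gamma(S/hS)$, and $E(S,h)$ the normal subgroup of
$E(S)$ generated by the matrices $e_{ij}(hf)$.

When $P_0$ is free, we fix a basis of it and call a basis of $P_S$
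\emph{normalized} if it reduces to that basis at $Y=0$. If $P$ is free over
$S$, then normalized bases exist. We write bases as rows, so that two
normalized bases are related by $\Phi'=\Phi\gamma$ with $\gamma\in G(S)$.

The following form of Quillen's patching theorem reduces our problem to local
rings.

\begin{lemma}\label{lem:patch}
If $P$ is free over $R_\mm$ for every maximal ideal $\mm$ of $R$, then $P$ is
extended.
\end{lemma}
\begin{proof}
Let $A$ be any $R$-algebra, possibly noncommutative, and $M$ a finitely
presented $A[T]$-module. By~\cite[Thm.~V.1.6]{Lam}, if $M_\mm$ is extended from
$A_\mm$ for all $\mm$, then $M$ is extended from $A$. As in the Swan--Weibel
homotopy trick, take $A=R\Y$ and let $M$ be the base change of $P$ along
$A\to A[T]$, $y\mapsto Ty$. Each $M_\mm$ is free. Hence the fibres of $M$ at
$T=1$ and $T=0$ are isomorphic, and these are $P$ and $P_0\otimes_RA$.
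\end{proof}

Bases will be glued by means of the next observation.

\begin{lemma}\label{lem:meet}
Let $S,S'$ be subrings of a domain $T$ and $R=S\cap S'$. Then
$G(R)=G(S)\cap G(S')$. If $P$ is a projective $R\Y$-module, then a family in
$P_T$ which is a basis of both $P_S$ and $P_{S'}$ is a basis of $P$.
\end{lemma}
\begin{proof}
We have $R\Y=S\Y\cap S'\Y$, which gives the first claim. Since $P$ is a direct
summand of a free module, also $P=P_S\cap P_{S'}$. So the family lies in $P$,
and the coordinates of any element of $P$ lie in $R\Y$.
\end{proof}

An inclusion of domains $R\subseteq S$ is an \emph{analytic isomorphism along}
$h\in R\setminus\{0\}$ if $R/hR\to S/hS$ is bijective. In that case
$S=R+hS$ and $R\cap hS=hR$. Iterating these equalities gives
\begin{equation}\label{eq:analytic}
 S_h=R_h+h^NS\quad\text{for all }N,\qquad R_h\cap S=R .
\end{equation}

\section{Gr\"obner bases and valuation rings}

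Let $F$ be a field. A \emph{monomial} of $F\Y^n$ is a product $\varepsilon_iw$
of a canonical basis vector and a word. We compare monomials by the length of
$w$, then by $i$, then lexicographically. This is a well-ordering. With words
ordered by length and then lexicographically, leading monomials satisfy
$\lm(vf)=\lm(v)\lm(f)$ for nonzero $v\in F\Y^n$ and $f\in F\Y$. A monomial $m$
is a \emph{prefix} of every monomial $mw$. A tuple of vectors is
\emph{interreduced} if, among its nonzero members, no leading monomial is a
prefix of that of another member.

We recall the consequences of Cohn's weak algorithm~\cite[Ch.~2]{Cohn} that we
need.

\begin{lemma}\label{lem:gb}
\begin{enumerate}
\item Every $r$-tuple in $F\Y^n$ becomes interreduced after right
multiplication by an element of $E(F)$.
\item The nonzero members $v_i$ of an interreduced tuple are a basis of the
submodule $M$ that they generate. The leading monomial of each nonzero element
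of $M$ has some $\lm(v_i)$ as a prefix.
\item Ascending chains of $r$-generated submodules of $F\Y^n$ are stationary.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) While $\lm(v_j)=\lm(v_i)w$ for some $i\ne j$, cancel the leading term of
$v_j$ by a scalar multiple of $v_iw$. This terminates because the monomials are
well-ordered.

(2) The nonzero terms of a sum $\sum v_if_i$ have distinct leading monomials.

(3) Let $M$ be the union of a chain $(M_i)$. Call a leading monomial of a
submodule minimal if no proper prefix of it is a leading monomial of that
submodule. Any finitely many minimal leading monomials of $M$ are minimal
leading monomials of $M_i$ for large $i$. By (1) and (2), $M$ therefore has at
most $r$ of them. So some $M_i$ has the same leading monomials as $M$, and then
$M_i=M$.
\end{proof}

\begin{corollary}\label{cor:field}
Projective $F\Y$-modules are free, and $G(F)\subseteq E(F)$.
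\end{corollary}
\begin{proof}
The first claim follows from (1) and (2). Given $\gamma\in G(F)$, choose
$e\in E(F)$ such that the columns of $\gamma e$ are interreduced. They generate
$F\Y^r$, so their leading monomials are $\varepsilon_1,\dots,\varepsilon_r$ in
some order. Thus $\gamma e$ is constant, and $\gamma e=e|_{Y=0}\in E(F)$.
\end{proof}

We now pass to valuation rings. The result is contained in the work of
Dicks~\cite{Dicks}, and we give a short direct proof.

\begin{proposition}\label{prop:valuation}
If $V$ is a valuation ring of finite Krull dimension, then every projective
$V\Y$-module $P$ is free.
\end{proposition}
\begin{proof}
Dimension zero is Corollary~\ref{cor:field}. Suppose that $\dim V=1$. Let $K$
be the fraction field and $F=V/\mm$ the residue field, and denote reduction
modulo $\mm$ by a bar. View $P$ as a direct summand of $V\Y^n$, so that
$P=P_K\cap V\Y^n$.

Among the bases $(p_1,\dots,p_r)$ of $P_K$ contained in $P$, choose one for
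which $M=\sum\bar p_iF\Y$ is maximal. This is possible by
Lemma~\ref{lem:gb}(3). Elementary matrices lift from $F$ to $V$, so we may
assume that $\bar p_1,\dots,\bar p_j$ are nonzero and interreduced, and that
$\bar p_i=0$ for $i>j$. We claim that $j=r$.

Suppose that $j<r$. Put $Q=\sum_{i\le j}p_iV\Y$, and let $U$ be the $V$-span of
the monomials having no $\lm(\bar p_i)$, $i\le j$, as a prefix. Choose a
nonzero $c\in\mm$ dividing all those coefficients of $p_1,\dots,p_j$ that lie
in $\mm$. Modulo $c$, each of these vectors has leading monomial
$\lm(\bar p_i)$ and an invertible leading coefficient. Division with remainder
gives $V\Y^n=Q+U+cV\Y^n$, and hence
\[
 V\Y^n=Q+U+c^lV\Y^n\qquad\text{for all }l .
\]
Extend the last coordinate form of $P_K$ to $K\Y^n$ and clear denominators.
This yields a linear form $\phi:V\Y^n\to V\Y$ with $\phi(Q)=0$ and
$\phi(p_r)=b\in V\setminus\{0\}$. As $\dim V=1$, there is $l$ with
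$b\notin c^lV$. Write $p_r=q+u+c^lv$ with $q\in Q$, $u\in U$ and $v\in V\Y^n$.
Applying $\phi$ shows that $u\notin c^lV\Y^n$. So if $a$ is a coefficient of
$u$ dividing all the others, then $c^l/a\in\mm$. The vector $p'=(p_r-q)/a$ lies
in $P$, and its reduction is that of $u/a$. This reduction is nonzero, and it
is not in $M$ by Lemma~\ref{lem:gb}(2). Replacing $p_r$ by $p'$ enlarges $M$, a
contradiction.

Thus $\bar p_1,\dots,\bar p_r$ are linearly independent over $F\Y$. Let
$\sum p_if_i\in P$ with $f_i\in K\Y$. If some $f_i$ were not in $V\Y$, then
dividing by a coefficient of least value and reducing would give a nontrivial
relation between the $\bar p_i$. Hence $(p_1,\dots,p_r)$ is a basis of $P$.

Finally, let $\dim V\ge2$, and take a prime $\pp$ with $0\ne\pp\ne\mm$. By
induction, $P$ has normalized bases $\Phi$ over $V_\pp$ and $\Phi'$ over
$V/\pp$. Over the field $\kappa=V_\pp/\pp$ they differ by an element of
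$G(\kappa)\subseteq E(\kappa)$, which lifts to $E(V_\pp)$. So $P_{V_\pp}$ has a
basis that reduces to $\Phi'$. Now $V$ is the preimage of $V/\pp$ in $V_\pp$,
and consequently $P$ is the preimage of $P_{V/\pp}$ in $P_{V_\pp}$. That basis
is therefore a basis of $P$.
\end{proof}

\section{Parametrizations}

We fix a prime field $k$, and all rings in this section and the next are
$k$-algebras. We call a ring \emph{geometric} if it is regular, local and
essentially of finite type over $k$. Since $k$ is perfect, these are the local
rings of smooth $k$-varieties.

Let $\lambda=(\lambda_1,\dots,\lambda_m)$ be commuting indeterminates. For
$\Theta\in G(k[\lambda])$ and $a\in S^m$, substituting $a$ for $\lambda$ gives
a matrix $\Theta(a)\in G(S)$.

\begin{definition}
An element $\gamma\in G(S)$ is \emph{parametrizable} if $\gamma=\Theta(a)$ for
some $m$, some $\Theta\in G(k[\lambda_1,\dots,\lambda_m])$ and some $a\in S^m$.
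\end{definition}

The parametrizable elements form a subgroup, and ring homomorphisms preserve
them. The point of the notion is that $a$ can be changed at will without losing
invertibility. Over a field, the family can be chosen elementary.

\begin{lemma}\label{lem:word}
Let $F$ be a field and $\gamma\in G(F)$. Then $\gamma=W(c)$ for some
$W\in G(k[\lambda])\cap E(k[\lambda])$ and $c\in F^m$.
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:field}, $\gamma$ is a product of matrices
$e_{i_lj_l}(c_lw_l)$ with $c_l\in F$ and words $w_l$. Replace each $c_l$ by
$\lambda_l$ to obtain $W'$, and put $W=W'\,(W'|_{Y=0})^{-1}$.
\end{proof}

The next lemma says that a small change of the parameters changes the matrix by
a factor without denominators.

\begin{lemma}\label{lem:cont}
Let $S$ be a domain, $0\ne h\in S$, $\Theta\in G(k[\lambda])$ and $a\in S_h^m$.
There is $N$ such that, for all $a'\in a+h^NS^m$, the matrices
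$\Theta(a)^{-1}\Theta(a')$ and $\Theta(a')\Theta(a)^{-1}$ are parametrizable
elements of $G(S)$.
\end{lemma}
\begin{proof}
Write $a=b/h^n$ with $b\in S^m$, and take new indeterminates
$\nu=(\nu_1,\dots,\nu_m)$ and $\eta$. The matrix
$\Theta(\lambda)^{-1}\Theta(\lambda+\nu)$ and its inverse are congruent to $1$
modulo $\nu$. Let $d$ bound their degrees in $\lambda$, and let $N\ge nd$.
Substituting $\lambda/\eta^n$ for $\lambda$ and $\eta^N\nu$ for $\nu$ then
gives an element of $G(k[\lambda,\nu,\eta])$. Its value at
$(b,(a'-a)/h^N,h)$ is $\Theta(a)^{-1}\Theta(a')$. The other product is treated
in the same way.
\end{proof}

We also need Gabber's presentation lemma; see~\cite[Thm.~3.1.1]{CTHK} for
infinite fields and~\cite[Thm.~1.1 and Rem.~1.3]{HK} for finite fields. Given a
reduced hypersurface $Z$ in a smooth $k$-variety and a point of $Z$, it
provides an \'etale map $\varphi$ from a neighbourhood of the point to an
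affine space such that, on that neighbourhood, $\varphi|_Z$ is an immersion and
$\varphi^{-1}(\varphi(Z))=Z$. Taking for $h$ a local equation of $\varphi(Z)$,
we obtain the following statement.

\begin{theorem}[Gabber, Hogadi--Kulkarni]\label{thm:gabber}
Let $R$ be geometric and let $\Delta\in R$ be a nonzero nonunit. There are a
subring $R_0\subseteq R$, which is a localization of a polynomial ring over
$k$, and $h\in R_0$ such that $R_0\subseteq R$ is an analytic isomorphism along
$h$ and $R_h=R_\Delta$.
\end{theorem}

\begin{proposition}\label{prop:param}
If $S$ is a localization of a geometric ring, then every element of $G(S)$ is
parametrizable.
\end{proposition}
\begin{proof}
We first show that this property passes from a domain $C$ to any localization
$S$. Let $\sigma_f$ denote the substitution $y\mapsto fy$ for all $y\in Y$. Let
$\gamma\in G(S)$, and let $f\in C$, invertible in $S$, be a common denominator
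for $\gamma$ and $\gamma^{-1}$. Both matrices have constant term $1$, so
$\sigma_f(\gamma)\in G(C)$, say $\sigma_f(\gamma)=\Theta(a)$. For a new
indeterminate $\mu$, the value of $\sigma_\mu(\Theta)\in G(k[\lambda,\mu])$ at
$(a,1/f)$ is $\gamma$.

In particular, the property holds for localizations of polynomial rings over
$k$, and it remains to prove it for a geometric ring $R$. By
Lemma~\ref{lem:word} we may assume that $R$ is not a field, and any
$\gamma\in G(R)$ can be written as $W(c)$ with $c\in R_\Delta^m$ for some
nonzero nonunit $\Delta$. Take $R_0$ and $h$ from Theorem~\ref{thm:gabber}.
By~\eqref{eq:analytic} and Lemma~\ref{lem:cont}, there is $c'\in(R_0)_h^m$ such
that $\delta=W(c)^{-1}W(c')$ is a parametrizable element of $G(R)$. Then
\[
 \gamma\delta=W(c')\in G(R)\cap G((R_0)_h)=G(R_0).
\]
So $\gamma\delta$ is parametrizable, and hence so is $\gamma$.
\end{proof}

As a first consequence, freeness descends from \emph{\'etale neighbourhoods},
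that is, along local, essentially \'etale homomorphisms with trivial residue
field extension.

\begin{corollary}\label{cor:etale}
Let $(R,\mm)$ be geometric and let $R'$ be an \'etale neighbourhood of $R$. If
a projective $R\Y$-module $P$ is free over $R'$ and over $R_\pp$ for all primes
$\pp\ne\mm$, then $P$ is free.
\end{corollary}
\begin{proof}
By the local structure of \'etale algebras~\cite[Ch.~V]{Raynaud}, we have
$R'=\bigl(R[T]/(h+Tq(T))\bigr)_{(\mm,T)}$ with $h\in\mm$ and $q(0)\notin\mm$.
Hence $R'/hR'=R/hR$, as observed by Lindel~\cite{Lindel}. If $h=0$, then
$R'=R$. Otherwise $R\subseteq R'$ is an analytic isomorphism along $h$, and $P$
is free over $R_h$ by Lemma~\ref{lem:patch}.

Let $\Phi$ and $\Phi'$ be normalized bases over $R_h$ and $R'$. By
Proposition~\ref{prop:param}, $\Phi'=\Phi\,\Theta(a)$ with $a\in(R'_h)^m$.
By~\eqref{eq:analytic} and Lemma~\ref{lem:cont}, there is $a'\in R_h^m$ with
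$\Theta(a)^{-1}\Theta(a')\in G(R')$. Then
$\Phi\,\Theta(a')=\Phi'\,\Theta(a)^{-1}\Theta(a')$ is a basis over both $R_h$
and $R'$. It is a basis of $P$ by Lemma~\ref{lem:meet}.
\end{proof}

\section{Blow-up criterion}

In this section, we show that freeness can be tested on a blow-up. The
essential case is a centre of codimension two.

Until the end of the proof of Lemma~\ref{lem:move}, let $(R,\mm)$ be geometric,
let $x,z$ be part of a regular system of parameters, and put $B=R/(x,z)$. We
assume that $R\to B$ has a ring section, by which we view $B$ as a subring of
$R$. Put $t=z/x$ and $s=1/t$. The charts of the blow-up of $(x,z)$ and their
overlap have the coordinate rings
\[
 R_1=R[t],\qquad R_2=R[s],\qquad R_{12}=R[t,s].
\]
Since $R_1\cong R[T]/(xT-z)$, and symmetrically for $R_2$, we have
\begin{equation}\label{eq:charts}
 R_1/xR_1=B[t],\quad R_1/tR_1=R/zR,\qquad
 R_2/zR_2=B[s],\quad R_2/sR_2=R/xR .
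\end{equation}
Moreover $R_1\cap R_2=R$ and $xR_{12}=zR_{12}$. Let
\[
 O_1=(R_1)_{(\mm,t)},\qquad O_2=(R_2)_{(\mm,s)} .
\]
The rings $R/zR$ and $R/xR$ are regular and local. So $O_1$ and $O_2$ are
geometric, and $R_1\subseteq O_1$ and $R_2\subseteq O_2$ are analytic
isomorphisms along $t$ and $s$ respectively. Note that
$R_{12}=R_1[1/t]=R_2[1/s]$.

\begin{lemma}\label{lem:lift}
The maps $\Gamma(R,z)\to\Gamma(R/xR,z)$ and $\Gamma(R,x)\to\Gamma(R/zR,x)$ are
surjective.
\end{lemma}
\begin{proof}
By symmetry, it suffices to lift $\gamma\in\Gamma(R/xR,z)$. Its constant term
lifts because $R$ is local, so we may assume that $\gamma\in G(R/xR)$. The ring
$R/xR=B\oplus z(R/xR)$ is geometric. By Proposition~\ref{prop:param}, $\gamma$
is the image of $\Theta(b+zc)$ for some $\Theta$, $b\in B^m$ and $c\in R^m$.
Reducing $\gamma$ modulo $z$ gives $\Theta(b)=1$. Hence
$\Theta(b+zc)\in\Gamma(R,z)$.
\end{proof}

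We can now factor elementary transition matrices. The argument is modelled on
Suslin's for Laurent polynomial rings~\cite{Suslin77}.

\begin{lemma}\label{lem:factor}
We have $E(R_{12},z)\subseteq\Gamma(R_1)\,\Gamma(R_2)$.
\end{lemma}
\begin{proof}
Put $H_1=\Gamma(R_1,x)$, $H_2=\Gamma(R_2,z)$ and $\mathcal S=H_1H_2$. The set
$\mathcal S$ is stable under conjugation by $\Gamma(R)$. We claim that it is
also stable under conjugation by $D^{\pm1}$, where
$D=\operatorname{diag}(t,1,\dots,1)$.

Let $h_1\in H_1$ and $h_2\in H_2$. By~\eqref{eq:charts} and
Lemma~\ref{lem:lift}, there are $\delta_1\in\Gamma(R,x)$ and
$\delta_2\in\Gamma(R,z)$ with $\delta_1\equiv h_1\bmod tR_1$ and
$\delta_2\equiv h_2\bmod sR_2$. Both lie in $H_1\cap H_2$. Thus
$h_1h_2=h_1'h_2'$ with
\[
 h_1'=h_1\delta_1^{-1}\delta_2\in H_1,\qquad
 h_2'=\delta_2^{-1}\delta_1h_2\in H_2 .
\]
Since $z\in tR_1$ and $x\in sR_2$, we have $h_1'\equiv1\bmod tR_1$ and
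$h_2'\equiv1\bmod sR_2$. The element $x$ is not a zero divisor in
$R_1/tR_1=R/zR$, so $xR_1\cap tR_1=xtR_1$ and $h_1'\in\Gamma(R_1,xt)$.
Likewise $h_2'\in\Gamma(R_2,zs)$. Conjugation by $D^{\pm1}$ fixes the identity
matrix and multiplies each entry by $1$, $t$ or $s$. It therefore sends
$\Gamma(R_1,xt)$ into $H_1$ and $\Gamma(R_2,zs)$ into $H_2$, which proves the
claim.

Consider the following subgroups of $\Gamma(R_{12})$:
\[
 \mathcal N=\{g:g\mathcal Sg^{-1}=\mathcal S\},\qquad
 \mathcal C=\{g:\mathcal Sg=\mathcal S\}.
\]
The group $\mathcal N$ contains $\Gamma(R)$ and $D$. So it contains all
diagonal matrices of powers of $t$, and all $e_{ij}(t^nf)$ with $f\in R\Y$ and
$n\in\mathbb Z$. Hence $E(R_{12})\subseteq\mathcal N$. The group $\mathcal C$
contains $H_2$ and is normalized by $\mathcal N$. So it contains all
$e_{ij}(t^nzf)$ and their conjugates under $E(R_{12})$. Hence
$E(R_{12},z)\subseteq\mathcal C$. Finally, $\mathcal C\subseteq\mathcal S$
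because $1\in\mathcal S$.
\end{proof}

The next lemma is the central step. It moves a transition matrix that is
trivial on the exceptional divisor into the elementary group.

\begin{lemma}\label{lem:move}
If $\gamma\in G(R_{12})$ and $\gamma\equiv1\bmod zR_{12}$, then
$\gamma\in G(R_1)\,E(R_{12},z)\,G(R_2)$.
\end{lemma}
\begin{proof}
\emph{Step 1: parameters at $s=0$.}
By Proposition~\ref{prop:param}, $\gamma=\Theta(a)$ with
$\Theta\in G(k[\lambda])$ and $a\in O_2[1/s]^m$. By~\eqref{eq:charts}, the ring
$B'=O_2/zO_2$ is a localization of $B[s]$, and the inclusion
$B[s]\subseteq R_2$ extends to a section $B'\to O_2$. So we can write $a=b+zc$
with $b\in B'[1/s]^m$ and $c\in O_2[1/s]^m$. Reduction modulo $z$ gives
$\Theta(b)=1$, and therefore
\[
 \gamma=\Theta(b+zc)\,\Theta(b)^{-1}.
\]
Apply Lemma~\ref{lem:cont} to the family
$\Theta(\lambda+\zeta\nu)\Theta(\lambda)^{-1}\in G(k[\lambda,\nu,\zeta])$ at
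the point $(b,c,z)$. We obtain $N_0$ with the following property. If
$b',c'\in R_{12}^m$ are congruent to $b,c$ modulo $s^{N_0}O_2$, then
\begin{equation}\label{eq:first}
 \gamma'=\Theta(b'+zc')\,\Theta(b')^{-1}
 \quad\text{satisfies}\quad
 \gamma^{-1}\gamma'\in G(O_2)\cap G(R_{12})=G(R_2).
\end{equation}
By~\eqref{eq:analytic} such pairs exist, and we fix one, $(b'',c')$.

\emph{Step 2: making the parameters generic at $t=0$.}
Apply Lemma~\ref{lem:word} to $\Theta$ over the field $k(\lambda)$. This gives
\[
 \Theta=W(u),\qquad W\in G(k[\mu])\cap E(k[\mu]),\qquad
 u\in k[\lambda][1/\Delta]^l,
\]
where $\mu=(\mu_1,\dots,\mu_l)$ and $0\ne\Delta\in k[\lambda]$. Choose
$N\ge N_0$, $N\geq1$, so large that all $t^Nb_i''$ and $t^Nzc_i'$ lie in
$tR_1$. Choose an integer $d>\deg\Delta$, and put
\[
 N_i=Nd^{\,i},\qquad b_i'=b_i''+s^{N_i}\qquad(1\le i\le m).
\]
Then~\eqref{eq:first} holds for $(b',c')$. Both $b_i'$ and $b_i'+zc_i'$ lie in
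$s^{N_i}(1+tR_1)$. If $\lambda_i$ is given the weight $N_i$, the monomials of
$\Delta$ have pairwise distinct weights. With $M$ the largest of these weights,
it follows that
\[
 \Delta(b'),\ \Delta(b'+zc')\in k^\times s^M(1+tR_1).
\]
These elements are units of $O_1[1/t]$. Hence $u(b')$ and $u(b'+zc')$ are
defined in $O_1[1/t]^l$, and they are congruent modulo $z$. Writing them as $v$
and $v+zw$ with $v,w\in O_1[1/t]^l$, we get
\[
 \gamma'=W(v+zw)\,W(v)^{-1}.
\]

\emph{Step 3: parameters at $t=0$.}
Apply Lemma~\ref{lem:cont} to the family $W(\mu+\zeta\nu)W(\mu)^{-1}$ at the
point $(v,w,z)$, now with $S=O_1$ and $h=t$. Together
with~\eqref{eq:analytic}, it gives $v',w'\in R_{12}^l$ such that
\[
 \gamma''=W(v'+zw')\,W(v')^{-1}
 \quad\text{satisfies}\quad
 \gamma''\gamma'^{-1}\in G(O_1)\cap G(R_{12})=G(R_1).
\]
As $W$ is a product of elementary matrices, $W(v'+zw')$ and $W(v')$ have the
same image in $E(R_{12})/E(R_{12},z)$. So $\gamma''\in E(R_{12},z)$, and
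$\gamma\in G(R_1)\gamma''G(R_2)$.
\end{proof}

Combining the two lemmas gives the criterion. We state it in the form needed
for an induction on the dimension.

\begin{theorem}\label{thm:blowup}
Assume that projective $S\Y$-modules are free for all geometric rings $S$ of
dimension less than $d$. Let $R$ be geometric of dimension at most $d$, and let
$I$ be a nonzero proper ideal with $R/I$ regular. If a projective $R\Y$-module
$P$ is free over every local ring of the blow-up of $\Spec R$ along $I$, then
$P$ is free.
\end{theorem}
\begin{proof}
The ideal $I$ is generated by part $x_1,\dots,x_c$ of a regular system of
parameters. We use induction on $c$. For $c=1$, the blow-up is $\Spec R$.

Let $c=2$, and write $I=(x,z)$ and $B=R/I$. We first arrange that $R\to B$ has
a section, by a standard construction (compare~\cite[Sec.~3.2]{MV}). As $B$ is
essentially smooth over $k$, there is a homomorphism from a polynomial ring
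$k[v]$ to $R$ whose composite with $R\to B$ is essentially \'etale. Let $R'$ be
the localization of $R\otimes_{k[v]}B$ at the preimage of the maximal ideal
under the multiplication map to $B$. Then $R'$ is an \'etale neighbourhood of
$R$. The diagonal is open in $\Spec(B\otimes_{k[v]}B)$, so $R'/IR'=B$, and the
second tensor factor provides a section. The blow-up of $IR'$ maps to that of
$I$, so $P_{R'}$ inherits the hypothesis. By the assumption on smaller
dimensions, $P$ is free over $R_\pp$ for all nonmaximal primes $\pp$. Thus
Corollary~\ref{cor:etale} allows us to replace $R$ by $R'$, and we are in the
setting of the preceding lemmas.

By Lemma~\ref{lem:patch}, $P$ has normalized bases $\Phi_1$ over $R_1$ and
$\Phi_2$ over $R_2$. It also has a normalized basis $\Psi$ over $B=R_1/(x,t)$.
The image of $\Phi_1$ over $R_1/xR_1=B[t]$ is $\Psi\beta$ with
$\beta\in G(B[t])\subseteq G(R_1)$. Replacing $\Phi_1$ by $\Phi_1\beta^{-1}$,
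we may assume that this image is $\Psi$. We do the same with $\Phi_2$. Then
$\Phi_2=\Phi_1\gamma$ with $\gamma\in G(R_{12})$ and
$\gamma\equiv1\bmod zR_{12}$. Lemmas~\ref{lem:move} and~\ref{lem:factor} give
$\gamma=\gamma_1\gamma_2$ with $\gamma_i\in\Gamma(R_i)$. So
$\Phi_1\gamma_1=\Phi_2\gamma_2^{-1}$ is a basis over both $R_1$ and $R_2$. It
is a basis of $P$ by Lemma~\ref{lem:meet}.

Now let $c\ge3$. By the case just treated, it suffices to show that $P$ is free
over each local ring $S$ of the blow-up of $(x_1,x_2)$. Such a ring is
geometric of dimension at most $d$, and by symmetry we may take it to be a
localization of $R[x_2/x_1]$. Then $IS=(x_1,x_3,\dots,x_c)S$. By the universal
property of blow-ups, the blow-up of $IS$ maps to that of $I$, so $P$ is free
over all its local rings. If $IS=S$, we are done. Otherwise $S/IS$ is a
localization of a polynomial ring over $R/I$, hence regular, and the induction
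hypothesis applies to $IS$.
\end{proof}

\section{Main theorem}

\subsection{Freeness on a birational model}

To use the criterion, we need a model of $\Spec R$ on which the module is
locally free. The following lemma reduces this to making one ideal principal.

\begin{lemma}\label{lem:ideal}
Let $R$ be geometric with fraction field $K$, and let $P$ be a projective
$R\Y$-module. There is a nonzero ideal $\ida\subseteq R$ such that $P$ is free
over every local ring $S$ with $R\subseteq S\subseteq K$ for which $\ida S$ is
principal.
\end{lemma}
\begin{proof}
A valuation ring $V$ of $K$ containing $R$ has Krull dimension at most the
transcendence degree of $K$ over $k$. By Proposition~\ref{prop:valuation}, $P$
is free over $V$, and hence over a finitely generated $R$-subalgebra of $V$.
The space of all such $V$ is quasi-compact~\cite[Ch.~VI, \S17]{ZS}. So there
are finitely generated $R$-subalgebras $C_1,\dots,C_l$ of $K$ such that $P$ is
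free over each $C_i$ and each $V$ contains some $C_i$. List nonzero generators
of all the $C_i$ as fractions $u_j=f_j/g_j$ with $f_j,g_j\in R$, and put
$\ida=\prod_j(f_j,g_j)$.

Suppose that $\ida S$ is principal. Then each $(f_j,g_j)S$ is invertible, hence
generated by $f_j$ or by $g_j$. So $u_j\in S$ or $u_j^{-1}\in S$. Choose a
valuation ring $V$ of $K$ dominating $S$, and $i$ with $C_i\subseteq V$. If a
generator $u_j$ of $C_i$ were not in $S$, then $u_j^{-1}$ would lie in the
maximal ideal of $S$, and so in that of $V$. This is impossible since
$u_j\in V$. Hence $C_i\subseteq S$.
\end{proof}

We use principalization in the following form.

\begin{theorem}[{Hironaka~\cite[Main Thm.~II]{Hironaka};
Cossart--Piltant~\cite[Prop.~4.4]{CP08}, \cite[Sec.~4]{CP19}}]
\label{thm:princ}
Let $R$ be geometric and let $\ida$ be a nonzero ideal. Suppose that $k=\QQ$ or
$\dim R\le3$. Then there is a sequence $X_N\to\dots\to X_0=\Spec R$ of blow-ups
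in nowhere dense regular closed subschemes such that $\ida\mathcal O_{X_N}$ is
locally principal.
\end{theorem}

\subsection{Descent to the base}

\begin{theorem}\label{thm:main}
Let $R$ be a commutative regular Noetherian ring. Suppose that
\begin{enumerate}
\item $R$ contains $\QQ$, or
\item $R$ is a finitely generated algebra over a field and $\dim R\le3$.
\end{enumerate}
Then, for every set $Y$, every finitely generated projective $R\Y$-module is
extended from $R$.
\end{theorem}
\begin{proof}
We first show by induction on $d$ that a projective $R\Y$-module $P$ is free if
$R$ is geometric of dimension $d$, where $d\le3$ when $k$ is finite. For $d=0$
this is Corollary~\ref{cor:field}. For $d\ge1$, apply Theorem~\ref{thm:princ}
to the ideal of Lemma~\ref{lem:ideal}. Then $P$ is free over all local rings of
$X_N$. The local rings of every $X_i$ are geometric of dimension at most $d$.
Suppose that $P$ is free over all local rings of $X_{i+1}$, and let
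$\xi\in X_i$. If $\xi$ is not on the centre, then $\mathcal O_{X_i,\xi}$ is a
local ring of $X_{i+1}$. If it is, then Theorem~\ref{thm:blowup} applies to
$\mathcal O_{X_i,\xi}$ and the ideal of the centre. In both cases $P$ is free
over $\mathcal O_{X_i,\xi}$. Descending to $i=0$ shows that $P$ is free.

In case (1), $R$ is a filtered colimit of smooth $\QQ$-algebras by Popescu's
theorem~\cite{Popescu}. An idempotent matrix defining $P$ comes from one of
them, so we may assume that $R$ is smooth over $\QQ$. In case (2), let $L$ be
the base field. There is a finitely generated subfield $L_0$ and a finitely
generated $L_0$-algebra $R_0$ such that $R=R_0\otimes_{L_0}L$ and $P$ is
defined over $R_0$. The ring $R_0$ has the same dimension as $R$, and it is
regular by faithful flatness. So we may assume that $R=R_0$. In both cases the
local rings of $R$ are now covered by the first paragraph, and
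Lemma~\ref{lem:patch} concludes the proof.
\end{proof}

\section{Applications}

\subsection{Serre's problem}

Projective modules over a polynomial or Laurent polynomial ring over a field
are free~\cite{Quillen,Suslin76,Swan}, and so are projective modules over a
local ring. Theorem~\ref{thm:main} thus has the following consequence.

\begin{corollary}\label{cor:serre}
Let $L$ be a field of characteristic zero. For all $n$ and $Y$, finitely
generated projective modules over each of the algebras
\[
 L[x_1,\dots,x_n]\Y,\qquad L[x_1^{\pm1},\dots,x_n^{\pm1}]\Y,\qquad
 L[[x_1,\dots,x_n]]\Y
\]
are free. For the first two algebras, this also holds over any field if
$n\le3$.
\end{corollary}

\subsection{Completion of unimodular matrices}

As in the commutative case, the result has a formulation in terms of matrices.

\begin{corollary}
Let $A$ be one of the algebras of Corollary~\ref{cor:serre}. Every right
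invertible $p\times q$ matrix $M$ over $A$ consists of the first $p$ rows of a
matrix in $\mathrm{GL}_q(A)$.
\end{corollary}
\begin{proof}
The kernel of $M$ is projective, hence free, and setting $Y=0$ shows that its
rank is $q-p$. Let the columns of $\Phi$ be a basis of it, and let $MM'=1$.
Then $(M'\ \Phi)$ is invertible and $M\,(M'\ \Phi)=(1\ \ 0)$.
\end{proof}

For example, let $L$ have characteristic zero, let $f,g\in L[x_1,\dots,x_n]$,
and let $c_1,\dots,c_l$ lie in the radical of $(f,g)$. Then
$1+\sum c_jy_j$ is invertible modulo $(f,g)$. So $(1+\sum c_jy_j,\,f,\,g)$ is
the first row of an invertible $3\times3$ matrix over
$L[x_1,\dots,x_n]\langle y_1,\dots,y_l\rangle$.

\subsection{Other coefficient rings}

Some hypothesis on $R$ is necessary in Theorem~\ref{thm:main}, already for one
variable, by an example of Schanuel~\cite{Bass62}. For $|Y|\ge2$, we do not
settle Serre's problem in positive characteristic with $n\ge4$ central
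variables. The proof shows that it would follow from Theorem~\ref{thm:princ} in
those dimensions. Our argument also does not cover rings of mixed
characteristic, nor group algebras of free groups, for which the substitution
$y\mapsto fy$ is not available.

\end{document}
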